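\documentclass[11pt,reqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\QQ}{\overline{Q}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
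\newcommand{\g}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\ot}{\otimes}
\newcommand{\vi}{${\sf (i)}\;$}
\newcommand{\vii}{${\sf (ii)}\;$}
\newcommand{\viii}{${\sf (iii)}\;$}
\DeclareMathOperator{\tr}{\mathtt{tr}}
\DeclareMathOperator{\Rad}{\mathtt{Rad}}
\DeclareMathOperator{\End}{\mathtt{End}}
\DeclareMathOperator{\Hom}{\mathtt{Hom}}
\DeclareMathOperator{\Rep}{\mathtt{Rep}}
\DeclareMathOperator{\ch}{\mathtt{ch}}
\DeclareMathOperator{\gr}{\mathtt{gr}}
\DeclareMathOperator{\per}{\mathtt{per}}

\begin{document}

\centerline{\Large\bf A Hodge index theorem for deformed}
\vskip 2mm
\centerline{\Large\bf preprojective algebras of higher rank}
\vskip 6mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a Hodge index theorem for every finite dimensional simple module
over a Gan--Ginzburg algebra, for any quiver and any parameters. The case
of equality determines all parameters at which the character of the module
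occurs: they form a rational linear space cut out by roots. The inequality
shows that the character is Lorentzian and that its multiplicities are
log-concave under moving a box. We deduce such inequalities for simple
modules over wreath product symplectic reflection algebras and quantized
quiver varieties, and for all irreducible admissible representations of
$U(p,q)$ and $GL_m(\C)$.
\end{abstract}

\section{Introduction}

\subsection{}
Gan and Ginzburg \cite{GG} attached to every quiver a family of algebras
which are rank $n$ versions of the deformed preprojective algebras
$\Pi_\la$ of Crawley-Boevey and Holland \cite{CBH}. Here is the definition.

Let $Q$ be a finite quiver with vertex set $I$; loops and multiple edges
are allowed. Its double $\QQ$ carries the involution $a\mapsto a^*$, which
exchanges the head $h(a)$ and the tail $t(a)$. Put $\ep(a)=1$ and
$\ep(a^*)=-1$ for $a\in Q$. Let $B=\C^I$ be the algebra of functions on
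$I$, with minimal idempotents $e_i$. Fix $n\geq 2$. Let $\B=B^{\ot n}$ be
the algebra of functions on $I^n$, and $T_\B\E$ the path algebra of the
product of $n$ copies of $\QQ$. For $x\in B$, $a\in\QQ$ and $\ell\in[1,n]$,
we write $x_\ell$ and $a_\ell$ for $x$ and $a$ placed in the $\ell$-th
factor, with $1$ in the other factors. In $T_\B\E\,\# S_n$, put
$$\tau_{\ell m}=\sum_{i\in I}(e_i)_\ell(e_i)_m\,s_{\ell m}\,,\qquad
s^a_{\ell m}=(e_{h(a)})_\ell(e_{t(a)})_m\,s_{\ell m}\,,\qquad
r_\ell=\sum_{a\in\QQ}\ep(a)\,a_\ell a^*_\ell\,,$$
where $s_{\ell m}$ is the transposition of $\ell$ and $m$.

\begin{definition}\label{def}
For $\la\in B$ and $\nu\in\C$, the algebra $\A_{n,\la,\nu}$ is obtained
from $T_\B\E\,\# S_n$ by imposing, for $\ell\ne m$ and $a,b\in\QQ$, the
relations
\begin{align}
r_\ell&=\la_\ell+\nu\sum_{k\neq\ell}\tau_{\ell k}\,,\tag{R1}\\
[a_\ell,b_m]&=-\nu\,\ep(a)\,\delta_{b,a^*}\,s^a_{\ell m}\,.\tag{R2}
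\end{align}
\end{definition}

One has $\A_{n,\la,0}=\Pi_\la^{\ot n}\#S_n$. Rescaling the edges of $Q$
multiplies $(\la,\nu)$ by an arbitrary nonzero constant. For an affine
Dynkin quiver, $\A_{n,\la,\nu}$ is Morita equivalent to a symplectic
reflection algebra \cite{EG} for a wreath product, by
\cite[Theorem 3.5.2]{GG}. Modules over $\A_{n,\la,\nu}$ will always be
finite dimensional.

\subsection{}
In rank one, the dimension vectors of the simple modules, and the
parameters at which they occur, were found by Crawley-Boevey \cite{CB}. In
higher rank, modules were constructed by Etingof and Montarani \cite{EM},
Gan \cite{Ga} and Montarani \cite{Mo}. For affine quivers, Bezrukavnikov
and Losev \cite{BL} proved Etingof's conjecture \cite{Et} on the number of
simple modules. Our purpose is to establish properties of \emph{all} simple
modules, for every quiver.

Let $K=\B\#S_n$, a semisimple algebra. A $K$-module $V$ decomposes under
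$\B$ as $\bigoplus_{\bi\in I^n}V_\bi$.

\begin{definition}
The \emph{dimension form} of $V$ is the symmetric $n$-linear form on $B$
given by
$$d_V(x^1,\ldots,x^n)=\tr_V(x^1_1\cdots x^n_n)
=\sum_{\bi\in I^n}\dim V_\bi\cdot x^1(i_1)\cdots x^n(i_n)\,.$$
Its \emph{radical} is $\Rad V=\{\theta\in B\mid d_V(\theta,\cdot,\ldots,\cdot)=0\}$.
\end{definition}

We show in \S\ref{s2} that the dimension form of a simple
$\A_{n,\la,\nu}$-module satisfies the same index theorem as the
intersection form of an irreducible projective variety of dimension $n$.
Positive functions on $I$ take the place of ample classes.

In \S\ref{s3} we use the case of equality to solve the deformation problem
which was studied for particular modules in \cite{EM} and \cite{Ga}. If $V$
is simple and $\nu\neq0$, then the $K$-module $V$ extends to
$\A_{n,\la',\nu'}$ if and only if $\nu\la'-\nu'\la$ lies in the kernel of
the $I\times I$ matrix $\big(\dim\,(e_i)_1(e_j)_2V\big)$.

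\subsection{}\label{s13}
The simple $K$-modules are indexed by the multipartitions
$\ka=(\ka^i)_{i\in I}$ of $n$. Write $m_V(\ka)$ for the multiplicity of
$\ka$ in $V$. A \emph{row} is a pair $p=(i,k)$ with $i\in I$ and $k\geq1$,
and $\be_p$ denotes the corresponding unit vector. In \S\ref{s4} we prove,
for $V$ simple and $\nu\neq 0$, an index theorem for these multiplicities.
It contains the inequality
\begin{equation}\label{logc}
m_V(\g)^2\ \geq\ m_V(\g+\be_p-\be_q)\;m_V(\g-\be_p+\be_q)\,,
\end{equation}
for any rows $p,q$ such that the three arguments are multipartitions.

In \S\ref{s5} we pass to infinite dimensional modules in Lie theory. We
obtain the same results for simple equivariant $\D$-modules with finite
multiplicities on any space of quiver representations. This covers
admissible simple modules over quantized quiver varieties, and the
multiplicities of a maximal compact subgroup in every irreducible
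admissible representation of $U(p,q)$ or $GL_m(\C)$.

The question whether multiplicities are log-concave was raised by Okounkov
\cite{Ok}. Huh, Matherne, M\'esz\'aros and St.~Dizier \cite{HMMS} proved
(\ref{logc}) for the weight multiplicities of finite dimensional simple
modules and Verma modules over $\mathfrak{sl}_m$. They conjectured it for
all simple modules with integral highest weight. Parabolic Verma modules
were treated in \cite{KMS}, and skew Schur polynomials in \cite{Zh} and
\cite{ND}. Those proofs start from a formula or a geometric model for the
character. Ours uses only the defining relations and simplicity, and the
conjecture is the special case of Corollary \ref{cor}\,\vii in which the
group is a torus.

\section{Hodge index theorem}\label{s2}

\subsection{}
In this section $V$ is an $\A_{n,\la,\nu}$-module. After rescaling, we may
and do assume that $\nu$ is real.

A \emph{metric} on $V$ is an $S_n$-invariant positive definite Hermitian
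form for which the spaces $V_\bi$ are mutually orthogonal. Given a metric,
denote adjoints by $\dagger$ and put, for $\ell\neq m$,
$$\mu_\ell=\sum_{a\in\QQ}[a_\ell,a_\ell^\dagger]\,,\qquad
G^{ab}_{\ell m}=\ep(b)\,[a_\ell,(b^*_m)^\dagger]
+\ep(a)\,[(a^*_\ell)^\dagger,b_m]\,.$$
The operator $\mu_\ell$ is Hermitian and preserves each $V_\bi$. From the
definition,
\begin{equation}\label{Gadj}
(G^{ab}_{\ell m})^\dagger=\ep(a)\ep(b)\,G^{a^*b^*}_{\ell m}\,.
\end{equation}

We say that $u\in\B$ \emph{omits} $\ell$ if it does not depend on the
coordinate $i_\ell$. Such a $u$ commutes with all $a_\ell$ and
$a_\ell^\dagger$. Since $r_\ell=\frac12\sum_a\ep(a)[a_\ell,a_\ell^*]$, we
have
\begin{equation}\label{omit}
\tr(u\,r_\ell)=\tr(u\,\mu_\ell)=0\qquad\text{if $u$ omits $\ell$.}
\end{equation}

For $z\in\C$, let
$$a_\ell(z)=a_\ell+z\,\ep(a)\,(a_\ell^*)^\dagger\,.$$
Together with the given action of $K$, these operators define an action of
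$T_\B\E\,\#S_n$ on $V$. Let $r_\ell(z)$ be the image of $r_\ell$ under this
action. Expanding, and using (R2) and
$(s^{a^*}_{\ell m})^\dagger=s^a_{\ell m}$, we find
\begin{align}
r_\ell(z)&=r_\ell-z\mu_\ell-z^2r_\ell^\dagger
=(1-z^2)\,r_\ell-z\mu_\ell+z^2(\la-\bar\la)_\ell\,,\label{rz}\\
[a_\ell(z),b_m(z)]&=(1-z^2)\,[a_\ell,b_m]+z\,G^{ab}_{\ell m}\,.\label{Fz}
\end{align}
The second equality in (\ref{rz}) comes from (R1), as $\tau_{\ell k}$ is
Hermitian.

\begin{lemma}\label{squares}
For any metric, any $\ell\neq m$, and any $u\in\B$ which omits $\ell$ and
$m$,
$$\tr(u\,\mu_\ell\mu_m)=\frac12\sum_{a,b\in\QQ}
\tr\big(u\,G^{ab}_{\ell m}(G^{ab}_{\ell m})^\dagger\big)\,.$$
\end{lemma}

\begin{proof}
The form $\tr(uXY)$ is symmetric and invariant on the Lie algebra of
operators commuting with $u$. For such operators, the Jacobi identity gives
$$\tr\big(u[X,X'][Y,Y']\big)
=\tr\big(u[X,Y][X',Y']\big)-\tr\big(u[X,Y'][X',Y]\big)\,.$$
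Take $X=a_\ell(z)$, $X'=a^*_\ell(z)$, $Y=b_m(z)$ and $Y'=b^*_m(z)$.
Multiply by $\frac14\ep(a)\ep(b)$ and sum over $a,b\in\QQ$. The
substitution $b\mapsto b^*$ shows that the two terms on the right
contribute equally. Thus
$$\tr\big(u\,r_\ell(z)r_m(z)\big)=\frac12\sum_{a,b}\ep(a)\ep(b)
\tr\big(u\,[a_\ell(z),b_m(z)]\,[a^*_\ell(z),b^*_m(z)]\big)\,.$$
On each side, add twice the constant term to the coefficient of $z^2$. This
operation kills $(1-z^2)^2$. By (\ref{Fz}) and (\ref{Gadj}), the right side
becomes the right side of the Lemma. By (\ref{rz}), the left side becomes
$$\tr(u\,\mu_\ell\mu_m)+\tr\big(u\,r_\ell(\la-\bar\la)_m\big)
+\tr\big(u\,(\la-\bar\la)_\ell\,r_m\big)\,.$$
The last two terms are zero by (\ref{omit}).
\end{proof}

\subsection{}
We next choose the metric. The following is a weighted form of the theorems
of Kempf--Ness \cite{KN} and King \cite{Ki}.

\begin{lemma}\label{metric}
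Let $w_1,\ldots,w_n\in\B$ be strictly positive functions such that $w_\ell$
omits $\ell$ and $\sigma w_\ell\sigma^{-1}=w_{\sigma(\ell)}$ for
$\sigma\in S_n$. Let $\phi\in\B$ be real and $S_n$-invariant, with
$\tr_V\phi=0$. If $V$ is simple, then it has a metric for which
$\sum_\ell w_\ell\mu_\ell=\phi$.
\end{lemma}

\begin{proof}
Start with any metric. On the group $\mathcal G$ of $K$-module
automorphisms of $V$, consider the function
$$\Psi(g)=\sum_{\ell,a}\tr\big(w_\ell\,(ga_\ell g^{-1})(ga_\ell g^{-1})^\dagger\big)
-2\sum_{\bi}\phi(\bi)\log\big|\det(g|_{V_\bi})\big|\,.$$
It is invariant under scalars, because $\tr_V\phi=0$. Put
$c(g)=\|g\|\,\|g^{-1}\|$, using operator norms. On the subgroup
$|\det g|=1$, the function $c$ is proper and the second sum in $\Psi$ is
$O(\log c(g))$.

By Burnside's theorem, $\End V$ has a basis consisting of products of an
element of $K$ and a word in the $a_\ell$. Let $L\geq1$ bound the lengths
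of these words. Conjugation by $g$ fixes the image of $K$ and has norm
$c(g)$ on $\End V$. Hence
$$c(g)\leq C\,\big(1+\max_{\ell,a}\|ga_\ell g^{-1}\|\big)^L$$
for a constant $C$. So the first sum in $\Psi$ grows at least like a
positive power of $c(g)$, and $\Psi$ attains its minimum.

Pull back the metric by a minimum point, so that the minimum is at $g=1$.
For Hermitian $\xi\in\End_KV$, the derivative of $\Psi(e^{s\xi})$ at $s=0$
is $2\tr\big(\xi(\sum_\ell w_\ell\mu_\ell-\phi)\big)$, and it must vanish.
The operator $\sum_\ell w_\ell\mu_\ell-\phi$ is itself Hermitian and
commutes with $K$. It is therefore zero.
\end{proof}

\subsection{}
We shall use Alexandrov's inequality for permanents, see \cite{vL}:
\emph{if $y^2,\ldots,y^n\in\RR^n_{>0}$ and $v\in\RR^n$ satisfy
$\per(v,y^2,\ldots,y^n)=0$, then $\per(v,v,y^3,\ldots,y^n)\leq0$, with
equality only for $v=0$.}

The rest of the paper depends on the next theorem.

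\begin{theorem}\label{index}
Let $Q$ be any quiver and $V$ a simple $\A_{n,\la,\nu}$-module. Let
$x^2,\ldots,x^n\in\RR^I_{>0}$ and $\theta\in\RR^I$. If
$d_V(\theta,x^2,x^3,\ldots,x^n)=0$, then
$$d_V(\theta,\theta,x^3,\ldots,x^n)\leq0\,.$$
Equality holds if and only if $\theta\in\Rad V$. In that case $V$ has a
metric for which $\mu_\ell=\theta_\ell$ and $G^{ab}_{\ell m}=0$ for all
$\ell\neq m$ and $a,b\in\QQ$.
\end{theorem}

\begin{proof}
Define strictly positive elements of $\B$ by
$$w_\ell=\sum_\pi\prod_{k\neq\ell}x^{\pi(k)}_k\,,\qquad
u_{\ell m}=\sum_\pi\prod_{k\neq\ell,m}x^{\pi(k)}_k\,.$$
Here $\pi$ runs over the bijections $[1,n]\smallsetminus\{\ell\}\to[2,n]$
in the first sum, and over the bijections
$[1,n]\smallsetminus\{\ell,m\}\to[3,n]$ in the second. The function
$\phi=\sum_\ell w_\ell\theta_\ell$ is $S_n$-invariant and has trace
$n!\,d_V(\theta,x^2,\ldots,x^n)=0$. Take a metric as in Lemma \ref{metric},
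and set $\xi_\ell=\mu_\ell-\theta_\ell$. Then $\sum_\ell w_\ell\xi_\ell=0$.

Fix $\bi\in I^n$ and put $y^k=(x^k(i_1),\ldots,x^k(i_n))$. For $v\in\RR^n$,
$$\per(v,y^2,\ldots,y^n)=\sum_\ell w_\ell(\bi)v_\ell\,,\qquad
\per(v,v,y^3,\ldots,y^n)=\sum_{\ell\neq m}u_{\ell m}(\bi)v_\ell v_m\,.$$
Expand the operators $\xi_\ell|_{V_\bi}$ in an orthonormal basis of the
real space of Hermitian operators on $V_\bi$. Apply Alexandrov's inequality
to each coordinate, and sum over the coordinates and over $\bi$. This gives
$$\sum_{\ell\neq m}\tr(u_{\ell m}\,\xi_\ell\xi_m)\leq0\,,$$
with equality only if all $\xi_\ell$ vanish.

The function $u_{\ell m}\theta_m$ omits $\ell$, so
$\tr(u_{\ell m}\mu_\ell\theta_m)=0$ by (\ref{omit}). Expanding the last sum
and applying Lemma \ref{squares}, we obtain
$$n!\,d_V(\theta,\theta,x^3,\ldots,x^n)
=\sum_{\ell\neq m}\tr(u_{\ell m}\xi_\ell\xi_m)
-\frac12\sum_{\ell\neq m}\sum_{a,b}
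\tr\big(u_{\ell m}G^{ab}_{\ell m}(G^{ab}_{\ell m})^\dagger\big)\ \leq\ 0\,.$$
If equality holds, then $\mu_\ell=\theta_\ell$ and $G^{ab}_{\ell m}=0$. By
(\ref{omit}), $\tr(u\theta_1)=0$ for every $u$ which omits $1$, that is,
$\theta\in\Rad V$. Conversely, $\theta\in\Rad V$ clearly gives equality.
\end{proof}

Taking all $x^k=1$, we see that for a simple module
\begin{equation}\label{radical}
\Rad V\ \text{ is the kernel of the matrix }\
\big(\dim\,(e_i)_1(e_j)_2V\big)_{i,j\in I}\,.
\end{equation}

\begin{remark}
In rank one, the family $a_\ell(z)$ is the hyperk\"ahler rotation of quiver
varieties, cf.\ \cite{Na}. Griffeth \cite{Gr1}, \cite{Gr2} introduced such
a rotation for modules over symplectic reflection algebras. Using
Kempf--Ness metrics and a norm identity related to Lemma \ref{squares}, he
matched the simple modules at real parameters with certain stable modules
over the undeformed algebra. Here the identity is proved for each pair
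$\ell,m$ separately and with an arbitrary weight $u$, which is what permits
the use of Alexandrov's inequality. The plan of solving an equation and
then applying a pointwise inequality follows the proof of the mixed Hodge
index theorem for K\"ahler manifolds, cf.\ \cite{Gro}.
\end{remark}

\subsection{}
A homogeneous polynomial with nonnegative coefficients is \emph{Lorentzian}
if it and each of its iterated partial derivatives is either zero or
log-concave on the positive orthant; see \cite[Theorem 2.30]{BH}. We count
the zero polynomial as Lorentzian. The property is preserved by
differentiation and by setting variables to zero. The Hessian of a
Lorentzian quadratic form has at most one positive eigenvalue. The
\emph{normalization} of a polynomial $\sum c_\g z^\g$ is
$\sum c_\g z^\g/\g!$.

\begin{corollary}\label{lor}
If $V$ is simple, then $P_V(x)=\frac1{n!}\,d_V(x,\ldots,x)$ is Lorentzian.
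\end{corollary}

\begin{proof}
Let $k\geq2$, fix positive $x^{k+1},\ldots,x^n$, and put
$f(x)=d_V(x,\ldots,x,x^{k+1},\ldots,x^n)$. For a positive $x$, let
$\langle\,,\rangle$ be the bilinear form obtained by leaving the first two
arguments free. By Theorem \ref{index},
$\langle y,y\rangle\langle x,x\rangle\leq\langle x,y\rangle^2$ for all real
$y$. Hence
$$\partial_y^2\log f(x)=k(k-1)\frac{\langle y,y\rangle}{\langle x,x\rangle}
-k^2\frac{\langle x,y\rangle^2}{\langle x,x\rangle^2}\leq0\,,$$
and $f$ is log-concave. For $k\leq 1$ this is obvious. Now let
$x^{k+1},\ldots,x^n$ tend to coordinate vectors.
\end{proof}

\section{Deformation of simple modules}\label{s3}

\subsection{}
For a $K$-module $V$, let $Z(V)\subset B\times\C$ be the set of all
$(\la',\nu')$ such that the action of $K$ extends to $\A_{n,\la',\nu'}$. It
is stable under multiplication by nonzero scalars. By (R1) and
(\ref{omit}), it lies in the linear space $L(V)$ defined by the equations
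$$\tr_V(u\la'_1)+\nu'\sum_{k>1}\tr_V(u\,\tau_{1k})=0\,,\qquad
u\in\B\ \text{ omitting }1\,.$$
The space $L(V)$ is defined over $\mathbb Q$, and its intersection with
$\nu'=0$ is $\Rad V$. Applying complex conjugation, we get
\begin{equation}\label{imag}
(\la',\nu')\in Z(V),\ \ \nu'\in\RR\quad\Longrightarrow\quad
\mathrm{Im}\,\la'\in\Rad V\,.
\end{equation}

The last assertion of Theorem \ref{index}, combined with (\ref{rz}) and
(\ref{Fz}), gives an explicit deformation along each real vector of the
radical.

\begin{lemma}\label{rotate}
Let $V$ be a simple $\A_{n,\la,\nu}$-module with $\nu\in\RR$, and let
$\theta\in\RR^I\cap\Rad V$. For a suitable metric and every $z\in\C$, the
operators $a_\ell(z)$ satisfy \emph{(R1)} and \emph{(R2)} with the
parameters $\big(\la-z\theta-z^2\bar\la,\ (1-z^2)\nu\big)$. \qed
\end{lemma}

\subsection{}
We can now show that, for a simple module, the trace conditions above are
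also sufficient.

\begin{theorem}\label{deform}
Let $Q$ be any quiver and $V$ a simple $\A_{n,\la,\nu}$-module, with
$\nu\neq0$.
\begin{itemize}
\item[\vi] $Z(V)=\{(\la',\nu')\mid \nu\la'-\nu'\la\in\Rad V\}$.
\item[\vii] On a dense Zariski open subset of $Z(V)$, the extension can be
chosen simple.
\item[\viii] There are positive roots $\alpha_1,\ldots,\alpha_k$ of $Q$ and
rational numbers $c_1,\ldots,c_k$ such that $Z(V)$ is given by the
equations $\la'\cdot\alpha_j=c_j\nu'$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume $\nu=1$, and write $R=\Rad V$ and $R_\RR=R\cap\RR^I$. The right side
of \vi is $L(V)$, so it contains $Z(V)$.

Let $Y\subset\la+R$ be the set of $\la'$ such that $V$ extends to a simple
$\A_{n,\la',1}$-module. Simplicity is a Zariski open condition on the
operators $a_\ell$, so $Y$ is constructible. By Lemma \ref{rotate}, for
$\theta\in R_\RR$ and small $z$, the set $Y$ contains
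$$(\la-z\theta-z^2\bar\la)/(1-z^2)=\la-z\theta+O(z^2)\,.$$
If a nonzero polynomial on $\la+R$ vanished on $Y$, its term of lowest
degree at $\la$ would vanish on $R_\RR$, which is impossible. Thus $Y$
contains a dense open subset of $\la+R$, and \vii will follow from \vi\!.

Call $\eta\in R_\RR$ \emph{generic} if it lies in no proper subspace of $R$
defined over $\mathbb Q$. Such vectors are dense in $R_\RR$. Suppose that
$(\zeta+\sqrt{-1}\,\eta,\,\nu')\in Z(V)$, with $\zeta,\nu'$ real and $\eta$
generic. We claim that
\begin{equation}\label{move}
\big((1-z^2)\zeta+\sqrt{-1}\,(1+z^2)\eta-z\theta,\ (1-z^2)\nu'\big)\in Z(V)
\end{equation}
for all $\theta\in R_\RR$ and $z\in\C$. Indeed, let $W$ be a composition
factor of a module which realizes the given point. By (\ref{imag}),
$\eta\in\Rad W$. Since $\Rad W$ is defined over $\mathbb Q$, it contains
$R$. So Lemma \ref{rotate} applies to each $W$, and the direct sum of the
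resulting modules proves the claim.

Let $\zeta$ be any real point of $\la+R$. Since $\zeta+\sqrt{-1}\,R_\RR$ is
Zariski dense in $\la+R$, there is a generic $\eta$ with
$\zeta+\sqrt{-1}\,\eta\in Y$. Putting $z=\sqrt{-1}$ in (\ref{move}), we get
$(2\zeta-\sqrt{-1}\,\theta,\,2)\in Z(V)$. Up to scalars, these are all the
points of $L(V)$ with $\nu'\neq0$.

Putting $z=1$ instead, we get $(-\theta+2\sqrt{-1}\,\eta,\,0)\in Z(V)$.
Apply (\ref{move}) to this new point, with $z=\sqrt{-1}$. It gives
$(-2\theta-\sqrt{-1}\,\theta',\,0)\in Z(V)$ for all
$\theta,\theta'\in R_\RR$. This completes the proof of \vi and \vii\!.

Finally, take a generic $\eta$. By \vi\!, the $\B$-module $V$ extends to
$\Pi_\eta^{\ot n}$. The composition factors of this extension are outer
tensor products of simple $\Pi_\eta$-modules. Let
$\alpha_1,\ldots,\alpha_k$ be the dimension vectors of the latter. By
\cite[Theorem 1.2]{CB}, they are positive roots with $\eta\cdot\alpha_j=0$.
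As $\eta$ is generic, they are orthogonal to $R$. On the other hand, $d_V$
is a sum of tensor products of the linear forms $\alpha_j$, so their common
kernel lies in $R$. Hence it equals $R$. Since $\la+R$ has a rational
point, the numbers $c_j=\la\cdot\alpha_j$ are rational. This proves
\viii\!.
\end{proof}

\begin{example}
Let $i$ be a vertex without loops and $n=kl$. Let $V=V_{(i,\ldots,i)}$ be
the Specht module of the rectangle with $k$ rows of length $l$, with all
edges acting by zero. Then $\Rad V=\{\theta\mid\theta(i)=0\}$, and $Z(V)$
is the hyperplane $\la'(i)=(k-l)\nu'$ of \cite{EM}. In general, by
(\ref{radical}), the codimension of $Z(V)$ is the rank of the matrix
$\big(\dim\,(e_i)_1(e_j)_2V\big)$.
\end{example}

\begin{remark}
For symplectic reflection algebras with $t=1$, Losev proved that the
parameters at which a given representation of the group extends form a
closed set, see \cite[\S2.1]{Et}. Theorem \ref{deform} is analogous to
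Verbitsky's theorem \cite{Ve} that a stable bundle with invariant Chern
classes deforms along a twistor family. It does not say which $K$-modules
underlie a simple module at some parameter, and we do not solve that
problem here.
\end{remark}

\section{Multiplicities}\label{s4}

\subsection{}
For each $i\in I$, let $X_i$ be an infinite set of variables. We use the
standard scalar product on symmetric functions in these sets, and write
$f^\perp$ for the adjoint of multiplication by $f$. For a finitely
supported array $\g=(\g^i_k)$ of nonnegative integers, put
$$s_\g=\prod_{i\in I}\det\big(h_{\g^i_k-k+l}(X_i)\big)_{k,l}\,,$$
where $h_k$ is the complete symmetric function. For a multipartition this
is a product of Schur functions. In general it is such a product up to
sign, or zero. The \emph{character} of a $K$-module $V$ is
$\ch V=\sum_\ka m_V(\ka)s_\ka$. We extend the notation of \S\ref{s13} by
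setting $m_V(\g)=\langle\ch V,s_\g\rangle$. If each vertex $i$ occurs $n_i$
times in $\bi$, then
\begin{equation}\label{dim}
\dim V_\bi=\Big\langle\ch V,\ \prod_i h_1(X_i)^{n_i}\Big\rangle\,.
\end{equation}
This number is the coefficient of $\prod_i x(i)^{n_i}/n_i!$ in $P_V$.

To reach the whole character, we apply Corollary \ref{lor} to larger
quivers. For $c\in\Z$, let $T_c$ be the linear operator on symmetric
functions which kills $s_\rho$ if the partition $\rho$ has a box of content
$-c$, and fixes $s_\rho$ otherwise. For $c>0$ it retains the partitions
with at most $c$ rows. In particular, $T_1(h_1^k)=h_k$. Similarly,
$T_{-1}(h_1^k)=s_{(1^k)}$.

The next construction is in the spirit of Gan's reflection functors
\cite{Ga}.

\begin{lemma}\label{leaf}
Let $V$ be a simple $\A_{n,\la,1}$-module, $i\in I$ and $c\in\Z$. Let $Q'$
be obtained from $Q$ by adding a vertex $j$ and an edge $b:i\to j$. Put
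$\la'=\la-ce_i+ce_j$. Then the algebra $\A_{n,\la',1}$ of $Q'$ has a simple
module $V'$ such that
$$\langle\ch V',\,f\cdot g(X_j)\rangle=\langle\ch V,\,f\cdot(T_cg)(X_i)\rangle$$
for all symmetric functions $g$, and all $f$ not involving $X_j$.
\end{lemma}

\begin{proof}
For $S\subset[1,n]$ and $\ell\notin S$, let
$$\Theta_S=\sum_{\sigma\in\mathrm{Sym}(S)}c^{\,\mathrm{cyc}(\sigma)}\sigma\,,
\qquad J_{\ell,S}=c+\sum_{m\in S}s_{\ell m}\,,$$
where $\mathrm{cyc}(\sigma)$ is the number of cycles of $\sigma$ on $S$. By
\cite{Ju}, we have
$\Theta_{S\cup\{\ell\}}=J_{\ell,S}\Theta_S=\Theta_SJ_{\ell,S}$, and
$\Theta_S$ acts on the Specht module of $\rho$ by the product of
$c+\text{content}$ over the boxes of $\rho$.

Given a sequence $\bi$ of $n$ vertices of $Q'$, let
$S=\{\ell\mid i_\ell=j\}$, and let $\bar\bi\in I^n$ be obtained by
replacing each $j$ with $i$. Define
$$V'_\bi=\Theta_SV_{\bar\bi}\,,\qquad V'=\bigoplus_\bi V'_\bi\,,$$
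with the action of $S_n$ induced from $V$. The formula for $\ch V'$ follows
from the description of $\Theta_S$ and Frobenius reciprocity.

We let the edges act on $V'_\bi$ as follows. If $\ell\notin S$ and
$a\in\QQ$, then $a_\ell$ acts as in $V$; it commutes with $\Theta_S$. If
$i_\ell=i$, then $b_\ell$ is multiplication by $J_{\ell,S}$. If $i_\ell=j$,
then $b^*_\ell$ is the inclusion
$\Theta_SV_{\bar\bi}\subset\Theta_{S\smallsetminus\{\ell\}}V_{\bar\bi}$. In
all other cases the edge acts by zero. These rules are $S_n$-equivariant.

Let us check (R1). If $i_\ell=j$, its left side is
$b_\ell b_\ell^*=J_{\ell,S\smallsetminus\{\ell\}}$, as required. If
$i_\ell=i$, its left side is that of $V$ minus
$b_\ell^*b_\ell=J_{\ell,S}$. This subtracts $c$ from $\la(i)$ and removes
the terms $s_{\ell m}$ with $m\in S$, again as required. At the other
vertices nothing changes.

For two edges of $\QQ$, relation (R2) is inherited from $V$. For $a\in\QQ$,
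the operator $a_\ell$ commutes with $b_m$ and $b^*_m$, since these act by
combinations of permutations which fix $\ell$ whenever $\ell\notin S$.
Clearly $[b_\ell^*,b_m^*]=0$. If $i_\ell=i_m=i$, both $b_\ell b_m$ and
$b_mb_\ell$ send $\Theta_Sv$ to $\Theta_{S\cup\{\ell,m\}}v$. Finally, if
$i_\ell=i$ and $i_m=j$, then
$$[b_\ell,b_m^*]=J_{\ell,S\smallsetminus\{m\}}-J_{\ell,S}=-s_{\ell m}\,.$$
So $V'$ is a module.

The sum of the $V'_\bi$ with $S=\emptyset$ is $V$. Each $V'_\bi$ is mapped
injectively into $V$ by a product of the $b_\ell^*$, and is the image of
$V_{\bar\bi}$ under a product of the $b_\ell$. Hence a nonzero submodule of
$V'$ meets $V$, so contains $V$, and so equals $V'$.
\end{proof}

\subsection{}
Here is the index theorem for multiplicities.

\begin{theorem}\label{types}
Let $Q$ be any quiver and $V$ a simple $\A_{n,\la,\nu}$-module, with
$\nu\neq0$. Let $\ka$ be a multipartition of size at most $n$.
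\begin{itemize}
\item[\vi] After all but finitely many variables are set to zero, the
normalization of $s_\ka^\perp\ch V$ is Lorentzian. In particular, this
holds for $\ch V$.
\item[\vii] If $|\ka|=n-2$, then the symmetric matrix
$\big(m_V(\ka+\be_p+\be_q)\big)_{p,q}$, indexed by the rows, has at most
one positive eigenvalue.
\item[\viii] Inequality \emph{(\ref{logc})} holds whenever its three
arguments are multipartitions.
\end{itemize}
\end{theorem}

\begin{proof}
Assume $\nu=1$. We apply Lemma \ref{leaf} repeatedly, adding the following
vertices for each $i\in I$.
\begin{itemize}
\item A chain of \emph{row vertices} $(i,n),(i,n-1),\ldots,(i,1)$. The
first is attached to $i$ and each of the others to its predecessor. For
$(i,k)$ we use $c=k$.
\item For each column of $\ka^i$, of length $k$ say, a \emph{column vertex}
attached to $(i,k)$, with $c=-1$.
\item For each variable retained from $X_i$, a \emph{variable vertex}
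attached to $i$, with $c=1$.
\end{itemize}
We obtain a simple module $V'$, and $P_{V'}$ is Lorentzian by Corollary
\ref{lor}. Differentiate $P_{V'}$ in the coordinate of each column vertex,
as many times as the length of the column. Then set to zero the coordinates
of the column vertices and of the vertices in $I$. The result is a
Lorentzian polynomial $P$ in the coordinates of the row and variable
vertices $v$.

We compute the coefficient of $\prod_v x(v)^{n_v}/n_v!$ in $P$ from
(\ref{dim}), removing the new vertices one at a time by Lemma \ref{leaf}. A
variable vertex $v$ attached to $i$ contributes $h_{n_v}(X_i)$. A column of
length $k$ contributes $s_{(1^k)}(X_{(i,k)})$. Therefore the chain at $i$,
with its columns, contributes $f_n(X_i)$, where
$$f_0=1\,,\qquad
f_k=T_k\big(s_{(1^k)}^{\,\ka^i_k-\ka^i_{k+1}}\cdot h_1^{\,n_{(i,k)}}\cdot f_{k-1}\big)\,.$$
The coefficient is the scalar product of $\ch V$ with the product of the
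contributions of all chains and variable vertices.

Now $T_kg$ is the unique combination of Schur functions with at most $k$
rows which agrees with $g$ in $k$ variables. In $k$ variables, the formula
for $s_\g$ as a ratio of alternants gives
$$s_{(1^k)}\,s_\g=s_{\g+(1^k)}\,,\qquad
h_1\,s_\g=\sum_{l\leq k}s_{\g+\be_l}\qquad(\g\in\Z_{\geq0}^k)\,.$$
So the columns build up the partition $\ka^i$, and each occurrence of the
vertex $(i,k)$ adds a vector $\be_{(i,l)}$ to it, summed over $l\leq k$.

Set the coordinates of the row vertices to zero. The coefficient is then
$\langle\ch V,\,s_\ka\prod_v h_{n_v}\rangle$, which is the coefficient of
the corresponding monomial in $s_\ka^\perp\ch V$. This proves \vi\!.

Next let $|\ka|=n-2$, and set the coordinates of the variable vertices to
zero. We get a Lorentzian quadratic form whose Hessian has entries
$$\sum_{p'\leq p}\ \sum_{q'\leq q}m_V(\ka+\be_{p'}+\be_{q'})\,,$$
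where $(i',k')\leq(i,k)$ means $i'=i$ and $k'\leq k$. By a unitriangular
change of basis, it is congruent to the part of the matrix in \vii indexed
by the rows $(i,k)$ with $k\leq n$. The remaining entries of that matrix
are zero. This proves \vii\!.

In \viii we may assume that $p\ne q$ and that the right side is positive.
The array $\ka=\g-\be_p-\be_q$ is the componentwise minimum of two
multipartitions, so it is a multipartition. The principal submatrix in \vii
with indices $p,q$ has positive diagonal and is not positive definite.
Hence its determinant is at most zero, which is (\ref{logc}).
\end{proof}

\subsection{}
Let $\Gamma\subset SL_2(\C)$ be a finite group and
$\mathbf\Gamma_n=S_n\ltimes\Gamma^n$. The irreducible representations of
$\mathbf\Gamma_n$ are indexed by the multipartitions of $n$ with one
component for each irreducible representation of $\Gamma$. Let
$\mathsf H_{t,c}(\mathbf\Gamma_n)$ be the symplectic reflection algebra,
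and let $k$ be the value of $c$ on the transpositions. The Morita
equivalence of \cite[Theorem 3.5.2]{GG} has $\nu=k|\Gamma|/2$. It is given
by an idempotent of $\C[\mathbf\Gamma_n]$ which also defines a Morita
equivalence of $\C[\mathbf\Gamma_n]$ with $K$. It therefore preserves
multiplicities, and we obtain:

\begin{corollary}
If $k\neq0$, then the conclusions of Theorem \ref{types} hold for the
multiplicities of $\mathbf\Gamma_n$ in every finite dimensional simple
$\mathsf H_{t,c}(\mathbf\Gamma_n)$-module. \qed
\end{corollary}

\section{Equivariant $\D$-modules}\label{s5}

\subsection{}
Let $G=\prod_{i\in I}GL_{N_i}$, with all $N_i\geq 1$. Its weight lattice
has the basis $\be_p$, where $p=(i,k)$ and $k\leq N_i$. Let $M$ be a
rational representation of $G$ with finite multiplicities $m_M(\g)$, on
which the diagonal subgroup of scalars $\C^*$ acts by a character. Extend
$m_M$ from dominant weights to all weights by the rule
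$m_M(w(\g+\rho)-\rho)=\mathrm{sgn}(w)\,m_M(\g)$, for $w$ in the Weyl group.

\begin{definition}\label{lorrep}
We call $M$ \emph{Lorentzian} if, for every dominant weight $\ka$:
\begin{itemize}
\item[(a)] the matrix $\big(m_M(\ka+\be_p+\be_q)\big)_{p,q}$ has at most
one positive eigenvalue;
\item[(b)] the polynomial $\sum_\g m_M(\ka+\g)\,z^\g/\g!$ is Lorentzian,
where $\g$ runs over the nonnegative weights supported on the factors with
$N_i=1$.
\end{itemize}
\end{definition}

As in the proof of Theorem \ref{types}, condition (a) implies (\ref{logc})
whenever the three weights are dominant. The rows $p$ and $q$ may belong to
different factors of $G$. The property is unaffected by twisting $M$ with a
character of $G$. If the factors are divided into two groups,
$G=G'\times G''$, then it passes from $M$ to the $G''$-module $M^{G'}$.

\subsection{}
Let $\D$ be the algebra of polynomial differential operators on
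$\Rep(Q,N)=\bigoplus_{a\in Q}\Hom(\C^{N_{t(a)}},\C^{N_{h(a)}})$. A module
over an algebra with a group action is called \emph{equivariant} if it
carries a rational action of the group with $g(Dv)=g(D)g(v)$. Let $M$ be an
equivariant $\D$-module which is simple over $\D$. We recall Montarani's
construction \cite{Mo}, in our sign convention.

Put $U_i=(\C^{N_i})^*$ and $U=\bigoplus U_i$, and let $E_{pq}\in\End U$ be
the matrix units. We identify the Lie algebra of $G$ with
$\bigoplus\End U_i$. The algebra $\D$ is generated by the entries of
$G$-invariant matrices
$$X^a=\sum X^a_{pq}\ot E_{pq}\in\D\ot\Hom(U_{t(a)},U_{h(a)})\,,\qquad a\in\QQ\,.$$
For $a\in Q$, the entries of $X^{a^*}$ are the coordinates, and those of
$X^a$ are minus the partial derivatives. Thus
$$[X^a_{pq},X^b_{p'q'}]=-\ep(a)\,\delta_{b,a^*}\delta_{pq'}\delta_{qp'}\,.$$
Let
$$V=(M\ot U^{\ot n})^G\,.$$
Let $K$ act on $U^{\ot n}$ in the natural way, and let $a_\ell$ act as
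$X^a$ on $M$ and the $\ell$-th copy of $U$. Then (R2) holds with $\nu=1$.

Put $R=\sum_a\ep(a)X^aX^{a^*}$. For $p,q$ at the same vertex $i$, we have
$$[R_{pq},X^b_{p'q'}]=\delta_{qp'}X^b_{pq'}-\delta_{pq'}X^b_{p'q}\,.$$
This says that the element $E_{qp}$ of the Lie algebra acts on $\D$ as
$-\mathrm{ad}\,R_{pq}$. So $E_{qp}+R_{pq}$ commutes with $\D$ on $M$. By
Schur's lemma and equivariance, it is a scalar of the form
$\chi(i)\delta_{pq}$. On $G$-invariant vectors we therefore get
$$r_\ell=\chi_\ell+\sum_{p,q}\sum_{m=1}^n(E_{pq})_\ell(E_{qp})_m
=(\chi+N)_\ell+\sum_{m\neq\ell}\tau_{\ell m}\,,$$
where $p,q$ run over pairs at the same vertex. Hence (R1) holds with
$\la=\chi+N$. By Schur--Weyl duality, a multipartition $\g$ of $n$ has
$m_V(\g)=m_M(\g)$ if each $\g^i$ has at most $N_i$ rows, and $m_V(\g)=0$
otherwise.

We do not claim that $V$ is simple. The point of the next proof is that a
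single composition factor carries all the multiplicities that we need.

\begin{theorem}\label{dmod}
Let $Q$ be any quiver and $M$ a simple $\D$-module on $\Rep(Q,N)$ which is
$G$-equivariant. Assume that some irreducible representation of $G$ occurs
in $M$ with finite nonzero multiplicity. Then all multiplicities are
finite, and $M$ is Lorentzian.
\end{theorem}

\begin{proof}
Let $M_0\neq0$ be a finite dimensional isotypic component. For any finite
dimensional $G$-module $F$, the map $(\D\ot M_0\ot F)^G\to(M\ot F)^G$ is
onto. By Hilbert's finiteness theorem applied to $\gr\D$, its source is a
finitely generated right $\D^G$-module. The annihilator of $M_0$ has finite
codimension in $\D^G$, so the image is finite dimensional. Thus all
multiplicities are finite.

The scalars $\C^*\subset G$ act trivially on $\D$, so they act on $M$ by a
character $t\mapsto t^n$. Fix a dominant weight $\ka$. Twisting $M$ and
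$\ka$ by a high power of the product of the determinants, we may assume
that all entries of $\ka$ are positive and that $n\geq2+\sum_iN_i$. Form
$V$ with this value of $n$.

Let $\mathcal B=(\D\ot\End U^{\ot n})^G$, and let $A\subset\mathcal B$ be
the subalgebra generated by $K$ and the $a_\ell$. The module
$M\ot U^{\ot n}$ is simple over $\D\ot\End U^{\ot n}$. Averaging over $G$
shows that $V$ is either zero or simple over $\mathcal B$.

Choose disjoint subsets $S_i\subset[1,n]$ with $|S_i|=N_i$. Let $\se\in K$
be the product, over $i\in I$, of the idempotent
$\prod_{\ell\in S_i}(e_i)_\ell$ and the antisymmetrizer of $S_i$. It
projects the tensor factors in $S_i$ onto the line $\wedge^{N_i}U_i$. We
claim that
\begin{equation}\label{corner}
\se\mathcal B\se=\se A\se\,.
\end{equation}
Filter $\D$ by the degree in the generators $X^a_{pq}$. Then
$\gr\mathcal B$ is the algebra of equivariant polynomial maps from the
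space of representations of $\QQ$ on $U$ to $\End U^{\ot n}$. By the first
fundamental theorem of invariant theory, it is spanned by the elements
$f\cdot(\pi^1\ot\cdots\ot\pi^n)\sigma$. Here $\sigma\in S_n$, the
$\pi^\ell$ are paths in $\QQ$, and $f$ is a product of traces of closed
paths. An endomorphism of $U_i$ acts as a derivation on $\wedge^{N_i}U_i$
by its trace. So, for a closed path $\pi$ at $i$,
$$\tr(\pi)\,\se=\se\Big(\sum_{\ell\in S_i}\pi_\ell\Big)\se
\qquad\text{in }\gr\mathcal B\,.$$
Hence $\gr(\se\mathcal B\se)$ is spanned by symbols of elements of
$\se A\se$, and (\ref{corner}) follows by induction on the degree.

By (\ref{corner}), $\se V$ is zero or simple over $\se A\se$. So in a
composition series of the $\A_{n,\la,1}$-module $V$, at most one factor
$V^0$ is not killed by $\se$; put $V^0=0$ if there is none. If every $\g^i$
has exactly $N_i$ rows, then $\se$ does not kill the simple $K$-module
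$\g$, because the Specht module of $\g^i$ contains the sign representation
of $S_{N_i}$. Consequently
$$m_M(\g)=m_V(\g)=m_{V^0}(\g)$$
for all dominant $\g$ with positive entries. The equality extends to all
weights $\g$ with positive entries, since the sign rule for $m_M$ agrees
with the one for $s_\g$ and preserves positivity of the entries.

Condition (a) of Definition \ref{lorrep} now follows from Theorem
\ref{types}\,\vii for $V^0$; the matrix is zero unless $|\ka|=n-2$. For
(b), we may assume $|\ka|\leq n$. Apply Theorem \ref{types}\,\vi\!, keeping
one variable of $X_i$ if $N_i=1$ and none otherwise. At a vertex with
$N_i=1$, only partitions with at most one row occur in $V^0$. So, by
Pieri's rule, the coefficient of $z^\g$ in $s_\ka^\perp\ch V^0$ is
$m_M(\ka+\g)$.
\end{proof}

\subsection{}
Divide the vertices into two sets, so that $G=G'\times G''$. Let $\Phi$ be
the map from the Lie algebra of $G$ to $\D$ given by vector fields. For a
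character $\chi$ of the Lie algebra $\mathfrak g'$ of $G'$, put
$$\mathcal Q_\chi=\D/\D\{\Phi(x)-\chi(x)\mid x\in\mathfrak g'\}\,,\qquad
\mathcal A_\chi=\mathcal Q_\chi^{\,G'}\,.$$
The algebra $\mathcal A_\chi$ is the quantum Hamiltonian reduction, and
$G''$ acts on it. We call an equivariant module \emph{admissible} if its
multiplicities are finite.

\begin{lemma}\label{reduce}
Every admissible $G''$-equivariant simple $\mathcal A_\chi$-module $L$ is
Lorentzian.
\end{lemma}

\begin{proof}
The $\D$-module $\widetilde M=\mathcal Q_\chi\ot_{\mathcal A_\chi}L$ is
$G$-equivariant and is generated by $\widetilde M^{G'}=L$. For $x$ in the
Lie algebra of $G$, the difference between the action of $x$ and that of
$\Phi(x)$ commutes with $\D$. It acts on $L$ by a scalar: by construction
if $x\in\mathfrak g'$, and by Schur's lemma if $x$ lies in the Lie algebra
of $G''$. So it is a scalar on $\widetilde M$, and every $\D$-submodule is
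$G$-stable.

As $L$ is simple, a submodule is proper exactly when it has no nonzero
$G'$-invariants. Hence the sum of all proper submodules is proper. The
quotient $M$ by this sum is simple, and $M^{G'}=L$. Theorem \ref{dmod}
applies to $M$, so $L$ is Lorentzian.
\end{proof}

\begin{corollary}\label{cor}
An admissible $H$-equivariant simple module is Lorentzian in each of the
following cases.
\begin{itemize}
\item[\vi] The algebra is a quantized Nakajima quiver variety, that is, the
quantum Hamiltonian reduction for any quiver, dimension vector, framing $w$
and parameter; and $H$ is a Levi subgroup of $\prod_iGL_{w_i}$.
\item[\vii] The algebra is the enveloping algebra of
$\mathfrak{gl}_m^{\oplus r}$, and $H$ is a Levi subgroup of $GL_m$, acting
diagonally.
\end{itemize}
\end{corollary}

\begin{proof}
For \vi\!, replace the framing space at each vertex $i$ by one new vertex
for each block of $H$ in $GL_{w_i}$, joined to $i$ by an edge. Then apply
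Lemma \ref{reduce} with $G''=H$.

For \vii\!, consider the differential operators on
$\bigoplus_{k=1}^{m-1}\Hom(\C^k,\C^{k+1})$. By \cite[\S2]{ELOR}, their
reductions by $GL_1\times\cdots\times GL_{m-1}$ are the algebras of global
twisted differential operators on the flag variety, with all possible
twists. By \cite{BB}, these are the quotients of $U(\mathfrak{sl}_m)$ by
all central characters. The identifications are $GL_m$-equivariant. On a
simple $\mathfrak{gl}_m^{\oplus r}$-module the center of the enveloping
algebra acts by scalars, so the module is simple over a tensor product of
$r$ such quotients. This tensor product is $\mathcal A_\chi$ for the quiver
consisting of $r$ chains, with dimensions $1,\ldots,m-1$, and one vertex
for each block of $H$, joined to the end of every chain. Lemma \ref{reduce}
applies again.
\end{proof}

\begin{example}
In \vii\!, take $r=1$ and $H=GL_p\times GL_q$, or $r=2$ and $H=GL_m$. We
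obtain the Harish-Chandra modules of all irreducible admissible
representations of $U(p,q)$, with $p+q=m$, and of $GL_m(\C)$. Thus, in any
such representation $L$, the multiplicities of a maximal compact subgroup
satisfy
$$m_L(\g)^2\geq m_L(\g+\alpha)\,m_L(\g-\alpha)$$
for every root $\alpha$ of $\mathfrak{gl}_m$ such that the three weights
are dominant. For $U(p,q)$ this includes the noncompact roots. No condition
of unitarity or integrality is needed.

For $r=1$ and $H$ a maximal torus, we obtain all simple weight modules with
finite dimensional weight spaces; to define the action of $H$, subtract one
fixed weight of the module from all weights. For highest weight modules,
(\ref{logc}) and Definition \ref{lorrep}(b) give the two conjectures of
\cite[\S3.1]{HMMS}.
\end{example}

\begin{remark}
The directions $\be_p-\be_q$ cannot be replaced by arbitrary ones. If $Q$
has no oriented cycles, then Theorem \ref{dmod} applies to
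$M=\C[\Rep(Q,N)]$. Its multiplicities include the dimensions of the weight
spaces of semi-invariants, and these are not log-concave in general, by
\cite{CDW}.
\end{remark}

\end{document}
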